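\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BS}{\mathbb S}
\newcommand{\BL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\sY}{\mathsf Y}
\newcommand{\se}{\mathsf e}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cofib}{cofib}

\begin{document}

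\title[Integral models of Poincar\'e embeddings]{Integral models of Poincar\'e embeddings\\ and the sharp unknotting theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\colon P\to W$ be an $r$-connected map from a finite $m$-dimensional complex to a Poincar\'e duality space of dimension $n\geq m+3$. We describe the space of all Poincar\'e embeddings of $f$, complements included, as a space of coherent Pontryagin--Thom collapse maps. The description is integral and allows arbitrary fundamental groups.

We deduce that $f$ Poincar\'e embeds if $r\geq 2m-n+1$, and does so uniquely if $r\geq 2m-n+2$. These are Wall's bounds for manifolds. For Poincar\'e spaces they were known in the metastable range, and otherwise with the loss of a dimension.

Beyond the unknotting range we construct a self-intersection invariant which decides existence when $r\geq 3m-2n+4$ and classifies the embeddings when $r\geq 3m-2n+5$.
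\end{abstract}

\maketitle

\section{Introduction}

We begin with the definition of the objects that we want to classify.

\begin{defin}[Levitt \cite{Levitt}, Klein \cite{Klein1}]\label{def-emb}
Let $(W,\partial W)$ be a Poincar\'e pair of dimension $n$ with $W$ connected, and let $P$ be a non-empty finite complex of dimension at most $m$. A \emph{Poincar\'e embedding} of a map $f\colon P\to W$ is a homotopy push-out
\begin{equation}\label{diag-square}
\vcenter{\xymatrix{A\ar[r]\ar[d]&P\ar[d]^f\\ C\ar[r]&W}}
\end{equation}
with a lift $\partial W\to C$, subject to two conditions. The map $A\to P$ is $(n-m-1)$-connected, and the fundamental class of $W$ makes $(P,A)$ and $(C,A\sqcup\partial W)$ Poincar\'e pairs of dimension $n$.
\end{defin}

A subpolyhedron $P$ of the interior of a compact manifold $W$ gives such a square. There $A$ is the boundary of a regular neighborhood and $C$ is the complement. In general there is no manifold, and $A$ and $C$ are part of the data. The Poincar\'e embeddings of a given map $f$ form a space $\cE(f)$. Its components are the weak equivalence classes of squares with fixed right-hand side.

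There are two basic questions. When does $f$ determine the square, and in particular the homotopy type of $C$? When it does not, what must be added to $f$ in order to rebuild the square?

Suppose that $n\geq m+3$ and that $f$ is $r$-connected, with $r\geq0$. For manifolds, Wall's embedding theorem \cite{Wall-thick} gives existence when $r\geq 2m-n+1$, and uniqueness under the \emph{unknotting condition}
\begin{equation}\label{equ-unknot}
r\geq 2m-n+2.
\end{equation}
For Poincar\'e spaces, Klein proved both statements with $r$ larger by one \cite{Klein1,Klein2}. He reached Wall's bounds in the metastable range, which is roughly $3m<2n$ \cite{Klein-comp}; see \cite{Klein-rel} for recent relative results. Lambrechts and Stanley \cite{LS} built a rational model of $C$ from one of $f$ under condition \eqref{equ-unknot}, and this was extended to manifolds with boundary in \cite{CLS}. The introduction of \cite{LS} records as an open question whether \eqref{equ-unknot} makes the Poincar\'e embedding itself unique. Our first result answers that question.

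\begin{thm}\label{thm-unknot}
If $n\geq m+3$ and $f$ is $r$-connected, then $\cE(f)$ is $(r+n-2m-2)$-connected. In particular:
\begin{enumerate}
\item[(i)] if $r\geq 2m-n+1$, then $f$ admits a Poincar\'e embedding;
\item[(ii)] if $r\geq 2m-n+2$, then any two Poincar\'e embeddings of $f$ are equivalent, so the homotopy type of the whole square \eqref{diag-square} depends only on the homotopy class of $f$.
\end{enumerate}
\end{thm}

This is the bottom case of a classification theorem. Duality attaches to $f$ a family of spectra $\sY$ over $P$. When $P$ is a closed manifold, $\sY$ is the virtual normal sphere bundle of $f$. Let $\nu$ be the Spivak fibration of $W$, in virtual dimension $-n$. Let $P\times_WP$ be the homotopy pull-back, on which the group $C_2$ acts by exchanging the factors. We define a spectrum
\begin{equation}\label{equ-L}
\BL(f)=\cofib\Big(P_!(\nu\otimes\sY\otimes\sY)\long\to
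\Big.\Big.(P\times_WP)_!(\nu\otimes\sY\boxtimes\sY)\Big)_{hC_2}.
\end{equation}
In words, $\BL(f)$ is the twisted stable homology of the space of unordered homotopical double points of $f$, relative to the diagonal. It is $(r+n-2m-1)$-connected. In Section \ref{section-mu} we construct a point $\mu(f)\in\Omega^\infty\BL(f)$, the \emph{self-intersection} of $f$. We write $\cA(f)$ for the space of paths from $\mu(f)$ to $0$.

\begin{thm}\label{thm-class}
If $n\geq m+3$ and $f$ is $r$-connected, then there is an $(r+2n-3m-4)$-connected map $\cE(f)\to\cA(f)$. In particular:
\begin{enumerate}
\item[(i)] if $r\geq 3m-2n+4$, then $f$ admits a Poincar\'e embedding if and only if $\mu(f)$ vanishes in $\pi_0\BL(f)$;
\item[(ii)] if $r\geq 3m-2n+5$ and $\mu(f)$ vanishes, then $\pi_1\BL(f)$ acts freely and transitively on the set of equivalence classes of Poincar\'e embeddings of $f$.
\end{enumerate}
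\end{thm}

In the first case not covered by Theorem \ref{thm-unknot}, the classification is elementary to state.

\begin{corol}\label{corol-first}
Suppose that $P$ is simply connected, $r\geq2$ and $n\geq m+4$. Let $G(f)$ be the quotient of $H^m(P;\BZ)\otimes H^m(P;\BZ)\otimes\pi_{r+1}(f)$ by the relations
\[
a\otimes b\otimes c=(-1)^{n-m+1}\,b\otimes a\otimes c .
\]
If $r=2m-n+1$, then the equivalence classes of Poincar\'e embeddings of $f$ are in bijection with $G(f)$. If $r=2m-n$, then a single element of $G(f)$ is the complete obstruction to their existence.
\end{corol}

Both theorems come from a model which is valid in every codimension at least three. A Poincar\'e embedding gives a sectioned space $Y=P\cup_AP$ over $P$. It also gives a collapse map
\[
e\colon W\cup_{\partial W}W\longrightarrow X=W\cup_CW\simeq W\cup_PY .
\]
Stably, $(Y,e)$ depends only on $f$. For closed $W$, the map induced by $e$ on cochains is a top-degree map in the sense of \cite{LS}.

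Now glue $k+1$ copies of $P$ along $A$, and $k+1$ copies of $W$ along $C$. This gives cosimplicial spaces $Y^\bullet$ and $X^\bullet$, whose $k$-th terms are fibrewise wedges of $k$ copies of $Y$ and of $X$. We call such a structure a \emph{coherent collapse} (Definition \ref{def-coherent}). Let $\cE_k(f)$ be the space of coherent collapses given only up to cosimplicial degree $k$.

\begin{thm}\label{thm-model}
If $n\geq m+3$, then $\cE(f)\simeq\lim_k\cE_k(f)$. The Poincar\'e embedding corresponding to a coherent collapse has
\[
A=\Tot Y^\bullet,\qquad C=\Tot X^\bullet .
\]
If $f$ is $r$-connected, then the map $\cE(f)\to\cE_k(f)$ is $\big((k+1)(n-m-2)+r-n+2\big)$-connected for every $k\geq1$.
\end{thm}

Thus a finite stage always suffices to rebuild the square, with no unknotting hypothesis.

Several ingredients and special cases are due to others. Downward induction on the codimension by fibrewise desuspension is Klein's method \cite{Klein1,Klein-comp}. That a $2$-connected space with a coherent comultiplication is a suspension is due to Hopkins \cite{Hopkins} and Klein--Schw\"anzl--Vogt \cite{KSV}; see also \cite{BH}. That collapse maps govern Poincar\'e embeddings in the metastable range goes back to Williams \cite{Williams}, Richter \cite{Richter} and Klein \cite{Klein-comp}. For $r=0$, Theorem \ref{thm-class} is a form of their results.

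The invariant $\mu(f)$ is modeled on those of Dax \cite{Dax} and Hatcher--Quinn \cite{HQ} for manifolds, and on Klein's obstruction for the diagonal \cite{Klein-diag}. For a manifold $W$, the first obstruction beyond Wall's theorem was studied by Habegger \cite{Habegger}. Skopenkov \cite{Skopenkov} extended the metastable range for highly connected PL manifolds in Euclidean space. Other higher-order approximations to spaces of Poincar\'e embeddings appear in \cite{GK,Klein-normal}.

Two points are new. We desuspend $A$ and $C$ simultaneously, so that every estimate gains the connectivity $r$ of $f$. We then show that the obstruction responsible for the lost dimension is cancelled exactly, through Poincar\'e duality, by the freedom in the choice of a push-off of $P$ (Proposition \ref{prop-cancel}).

The bound in Theorem \ref{thm-unknot}(ii) is optimal in every codimension at least three (Example \ref{ex-wedge}). We do not claim this for Theorem \ref{thm-class}. The results of \cite{Williams,Skopenkov} suggest that its range can be improved by one.

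\medskip
\noindent\textbf{Plan of the rest of the paper.}
Section \ref{section-notation} fixes notation. Section \ref{section-duality} expresses duality as a universal property. Section \ref{section-estimates} contains the connectivity estimates, and Section \ref{section-desusp} applies them to desuspensions. In Section \ref{section-model} we prove Theorem \ref{thm-model} and the cancellation result. Theorems \ref{thm-unknot} and \ref{thm-class} are proved in Section \ref{section-mu}. Section \ref{section-examples} contains the proof of Corollary \ref{corol-first} and examples of knotted embeddings.

\section{Notation and terminology}\label{section-notation}

We work with $\infty$-categories. All limits, colimits and fibres are homotopy invariant, and a commutative diagram includes its homotopies. A space or spectrum is \emph{$j$-connective} if it is $(j-1)$-connected. For a space this means non-empty when $j=0$, and it is no condition when $j<0$. A map is \emph{$j$-connected} if all its fibres are $j$-connective.

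Throughout, $f\colon P\to W$ is as in Definition \ref{def-emb} and is $r$-connected, with $r\geq0$. The spaces in a Poincar\'e pair are homotopy finite. We set
\[
q=n-m\geq3,\qquad \kappa=3q+r-n-4=r+2n-3m-4 .
\]

A space $U$ over a base $B$ is identified with the family of its fibres $U_b$. Its fibrewise suspension is $\Sigma U=B\cup_UB$, which has two sections. If $U$ is sectioned, then $\Sigma U$ is also the reduced fibrewise suspension, and we write $\bar U$ for the fibrewise suspension spectrum of $U$. A point $u\in U_b$ gives a point $[u]\in\Omega^\infty\bar U_b$.

For families of spectra over $B$ we write $\otimes$ for the fibrewise smash product and $\map_B$ for the spectrum of maps. We write $\Gamma_B$ for the spectrum of sections and $B_!$ for the colimit. The functor $f^*$ has a left adjoint $f_!$, and $f_!(f^*E\otimes E')\simeq E\otimes f_!E'$. For a sectioned space $Y$ over $P$ we have $f_!Y=W\cup_PY$.

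Let $\cC$ be the $\infty$-category of commutative squares with right-hand side $f$. An object is written $Z=(Z_P,Z_W)$. It consists of fibres $Z_p$ for $p\in P$ and $Z_w$ for $w\in W$, with maps $Z_p\to Z_{f(p)}$. Thus $\cC$ is a category of diagrams of spaces, and its limits and colimits are computed on fibres. The terminal object is $1=(P,W)$, and $\Sigma Z=1\cup_Z1$.

Let $V=\Sigma\partial W=W\cup_{\partial W}W$, sectioned by the first copy of $W$. We will use the following objects of $\cC$:
\[
U_0=(\emptyset,\partial W),\qquad U_1=(P,V),\qquad \Sigma U_0=(P\sqcup P,V).
\]
There is an inclusion $U_1\to\Sigma U_0$. By definition, $\cE(f)$ is the space of objects $(A,C)$ of $\cC$ under $U_0$ which satisfy Definition \ref{def-emb}. Its paths are the equivalences under $U_0$.

\section{Duality and collapse maps}\label{section-duality}

We use two standard facts.

The first is Costenoble--Waner duality \cite[Chapter 18]{MS}. A finite family of spectra $K$ over a finite complex $B$ has a dual $DK$, with a cell of dimension $-j$ for each $j$-cell of $K$. Slant product with one class in $\pi_0B_!(K\otimes DK)$ gives natural equivalences
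\[
\map_B(K,E)\simeq B_!(E\otimes DK),\qquad \map_B(DK,E)\simeq B_!(E\otimes K).
\]

The second is Spivak's theorem \cite{Spivak,Klein-dual}. The family $\nu=D\bar V$ has fibres $S^{-n}$, and the equivalence
\begin{equation}\label{equ-spivak}
\map_W(\bar V,E)\simeq W_!(E\otimes\nu)
\end{equation}
is cap product with $[W]$ when $E$ is a family of Eilenberg--Mac Lane spectra. We also write $\nu$ for $f^*\nu$.

Consider pairs $(T,e)$, where $T$ is a family of spectra over $P$ and $e\colon\bar V\to f_!T$. Such a pair gives a natural map
\[
e^\sharp\colon\map_P(T,E)\to\map_W(\bar V,f_!E),\qquad g\mapsto f_!(g)\circ e .
\]
We call the pair \emph{universal} if $e^\sharp$ is an equivalence for every $E$.

\begin{lemma}\label{lemma-universal}
There is a universal pair $(\sY,\se)$, and the space of universal pairs is contractible. The family $\sY$ is finite and $q$-connective. If $T$ is bounded below, then the following are equivalent:
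\begin{enumerate}
\item[(i)] $(T,e)$ is universal;
\item[(ii)] for every $E$, the map $\Gamma_PE\to\map_W(\bar V,f_!(E\otimes T))$ given by $\sigma\mapsto e^\sharp(\sigma\otimes\id)$ is an equivalence;
\item[(iii)] for every local system $\Lambda$ on $P$, cap product with $e_*[W]$ is an isomorphism from $H^i(P;\Lambda)$ to the $(n-i)$-th homology of $T$ with coefficients in $\Lambda$, twisted by the orientation character of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_P$ be the dual of the constant family $\BS$ over $P$. Its cells have dimension at least $-m$. By \eqref{equ-spivak} and the projection formula,
\[
\map_W(\bar V,f_!E)\simeq P_!(E\otimes\nu)\simeq\map_P(D_P\otimes\nu^{-1},E).
\]
So this functor of $E$ is corepresented by $\sY=D_P\otimes\nu^{-1}$, which proves the first assertions.

A pair $(T,e)$ amounts to a map $g\colon D_P\to T\otimes\nu$, and (i) says that $g$ is an equivalence. The map in (ii) is $P_!(E\otimes g)$. Thus (i) implies (ii), and (iii) is the case $E=H\Lambda$ of (ii).

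Assume (iii), so that $P_!(H\Lambda\otimes\cofib g)=0$ for all $\Lambda$. Take for $\Lambda$ the regular representation of $\pi_1(P,p)$. Then the bounded below spectrum $(\cofib g)_p$ has no lowest non-zero homotopy group. Hence $g$ is an equivalence.
\end{proof}

\begin{defin}\label{def-collapse}
A \emph{collapse} is an object $(Y,X)$ of $\cC$ under $U_1$ such that:
\begin{enumerate}
\item[(a)] all its fibres are simply connected;
\item[(b)] the map $f_!Y\to X$ is an equivalence;
\item[(c)] the structure map $e\colon V\to X\simeq f_!Y$ makes $(\bar Y,e)$ universal.
\end{enumerate}
The space of collapses is denoted by $\cN$. For $j\geq0$ we define $\cN_j$ in the same way, using objects under $\Sigma^jU_1=(P,\Sigma^jV)$ and requiring $(\Sigma^{-j}\bar Y,\Sigma^{-j}e)$ to be universal. Thus $\cN_0=\cN$.
\end{defin}

\begin{lemma}\label{lemma-recognize}
An object $Z=(A,C)$ under $U_0$ is a Poincar\'e embedding if and only if its fibres are simply connected and $\Sigma Z$ is a collapse.
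\end{lemma}

\begin{proof}
The map $f_!\Sigma A=W\cup_AP\to W\cup_CW=\Sigma C$ is a cobase change of $C\cup_AP\to W$. Also $H_*(\Sigma A,P)=H_*(P,A)$. If $Z$ is a Poincar\'e embedding, then $A\to P$ and its cobase change $C\to W$ are $2$-connected. So $\Sigma Z$ is a collapse by Lemma \ref{lemma-universal}(iii).

Conversely, suppose that the two conditions hold. Then $C\cup_AP\to W$ is a homology equivalence on fibres. Its fibres are simply connected, because $C\to C\cup_AP$ is $2$-connected. So the square is a push-out. Since $\sY$ is $q$-connective, the Hurewicz theorem shows that $A\to P$ is $(q-1)$-connected.

Conditions (iii) and (i) of Lemma \ref{lemma-universal} give the two duality isomorphisms for $(P,A)$. Every local system on $A$ comes from $P$, and every local system on $C$ comes from $W$. The five lemma therefore gives duality for $A$ and for $(C,A\sqcup\partial W)$.

Finally, since $\sY$ is finite, the chain complexes of $(P,A)$ and $(W,C)$ over the group rings are homotopy finite. So $A$ and $C$ are homotopy finite by \cite{Wall-fin}.
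\end{proof}

Suspension therefore defines maps $\cE(f)\to\cN_0\to\cN_1\to\cdots$.

\section{Connectivity estimates for squares}\label{section-estimates}

The following terminology keeps track of the gain that comes from the connectivity of $f$.

\begin{defin}\label{def-good}
An object $Z$ of $\cC$ is \emph{$c$-good} if all its fibres are $c$-connective and each map $Z_p\to Z_{f(p)}$ is $(c+r-1)$-connected.

A map $E\to M$ in $\cC$ is \emph{$a$-good} if $M$ has simply connected fibres, each map $E_w\to M_w$ is $a$-connected, and each map
\[
E_p\to M_p\times_{M_{f(p)}}E_{f(p)}
\]
is $(a+r-1)$-connected.

A map $U\to U'$ in $\cC$ has \emph{dimension at most $d$} if
\[
H^i(U'_P,U_P;\Lambda)=0\ \text{ for } i>d,\qquad H^i(U'_W,U_W;\Lambda')=0\ \text{ for } i>d-r,
\]
for all local systems $\Lambda$ pulled back from $P$ and $\Lambda'$ pulled back from $W$.
\end{defin}

\begin{lemma}\label{lemma-lift}
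Consider a lifting problem in $\cC$ for a map $U\to U'$ of dimension at most $d$ against an $a$-good map $E\to M$, where $a\geq3$. Then the space of lifts is $(a+r-1-d)$-connective.
\end{lemma}

\begin{proof}
First lift the $W$-component, using the Moore--Postnikov tower of $E_W\to M_W$. Its coefficient systems come from $W$, because the fibres of $M$ are simply connected. By obstruction theory the space of these lifts is $(a-(d-r))$-connective.

Given one of them, it remains to lift the $P$-component against the map $E_P\to M_P\times_{M_W}E_W$. The target has simply connected fibres over $P$. By the same argument, the space of these lifts is $(a+r-1-d)$-connective.
\end{proof}

\begin{lemma}\label{lemma-collapsegood}
If $Z=(Y,X)$ belongs to $\cN_j$, then $Z$ is $(q+j)$-good and $\Sigma^jU_1\to Z$ has dimension at most $n+j$.
\end{lemma}

\begin{proof}
Since $\bar Y\simeq\Sigma^j\sY$, the fibres of $Y$ are $(q+j)$-connective. The fibre $X_w$ is the pointed colimit of the spaces $Y_p$ over the fibre $F_w$ of $f$, so it is $(q+j)$-connective too. The space $F_w$ is obtained from any of its points by attaching cells of dimension at least $r$. So the cofibre of $Y_p\to X_{f(p)}$ is $(q+j+r)$-connective. This proves that $Z$ is $(q+j)$-good.

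By universality and \eqref{equ-spivak},
\[
\map_P(\bar Y,H\Lambda)\simeq\Sigma^{-j}P_!(H\Lambda\otimes\nu),
\]
which is $(-n-j)$-connective. This gives the bound over $P$. In the same way, the restriction map from $\map_W(\bar X,H\Lambda')$ to $\map_W(\Sigma^j\bar V,H\Lambda')$ is the $j$-fold desuspension of
\[
P_!f^*(H\Lambda'\otimes\nu)\to W_!(H\Lambda'\otimes\nu).
\]
The fibre of this last map is $(r-n)$-connective, which gives the bound over $W$.
\end{proof}

Now let $Z$ be an object with two sections $s_0,s_1\colon1\to Z$. We use $s_0$ as the base section. Let $Z^{\vee k}$ be the chain of $k$ copies of $Z$ in which $s_1$ of each copy is glued to $s_0$ of the next. Collapsing copies gives a $k$-cube with initial vertex $Z^{\vee k}$. Let $M^kZ$ be the limit of the cube with that vertex removed. For example, $M^2Z=Z\times Z$, and $Z\vee Z$ maps to it as $Z\times s_0\cup s_1\times Z$.

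Let $H(Z)\to Z\times Z$ be the map whose fibre over $(z,z')$ is the space of paths in $\Omega^\infty(\bar Z\otimes\bar Z)$ from
\[
([z]-[s_1])\otimes[z']
\]
to $0$. On each summand of $Z\vee Z$ one of the two factors is zero. This gives a natural lift $Z\vee Z\to H(Z)$.

\begin{lemma}\label{lemma-wedge}
Suppose that $Z$ is $c$-good, with $c\geq3$. Then:
\begin{enumerate}
\item[(i)] $Z^{\vee k}\to M^kZ$ is $(k(c-1)+1)$-good;
\item[(ii)] $Z\vee Z\to H(Z)$ is $(3c-2)$-good;
\item[(iii)] $H(Z)\to Z\times Z$ and $Z\to\Omega^\infty\bar Z$ are $(2c-1)$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
Each assertion concerns one fibre $Z_w$, or one map $Z_p\to Z_{f(p)}$, at a time. After choosing a path from $s_0$ to $s_1$, we may assume that these are pointed spaces and that the chains are ordinary wedges.

The space $M^kZ$ is built from a point by base changes of the maps $Z^{\vee i}\to M^iZ$ with $i<k$. By induction on $k$ it is simply connected. It is therefore enough to examine fibres over base points.

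We use the Goodwillie tower of the identity, which converges on simply connected spaces \cite{Goo2,Goo3}. Its $j$-th layer at $K$ is $\Omega^\infty(\partial_j\otimes\bar K^{\otimes j})_{h\Sigma_j}$, where $\partial_j$ is a wedge of $(1-j)$-spheres \cite{Johnson}.

Let $F_k(K)$ be the fibre of $K^{\vee k}\to M^kK$. The $j$-th layer of $F_k$ is the part of the $j$-th layer at $K^{\vee k}$ which involves all $k$ summands. It vanishes for $j<k$. It is $(j(c-1)+1)$-connective when $K$ is $c$-connective.

The cofibre of $\bar Z_p\to\bar Z_{f(p)}$ is $(c+r)$-connective. Hence the map that it induces on $j$-th layers is $(j(c-1)+r)$-connected. The lowest layer is $j=k$, and (i) follows.

For (ii), the Blakers--Massey and Freudenthal theorems show that
\[
F_2(K)\to\Omega^{\infty+1}(\bar K\otimes\bar K)
\]
is $(3c-2)$-connected for every $c$-connective $K$. The target is homogeneous of degree $2$, so it is the second Goodwillie approximation of $F_2$. The fibre of this map thus has exactly the layers with $j\geq3$, and the same two estimates apply.

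In (iii), the fibre of $H(Z)\to Z\times Z$ is the layer $j=2$ of $F_2$. The fibre of $K\to\Omega^\infty\bar K$ has the layers of the identity with $j\geq2$.
\end{proof}

\section{Coherent desuspension}\label{section-desusp}

A cosimplicial object $Z^\bullet$ of $\cC$ is \emph{co-Segal} if $Z^0=1$ and the edges $\{i-1,i\}\subset[k]$ induce equivalences $(Z^1)^{\vee k}\simeq Z^k$. We use the same term for truncated cosimplicial objects. For a co-Segal object, the $k$-th matching object is $M^kZ^1$.

For $Z\in\cC$, let $N^kZ$ be the union of $k+1$ copies of $1$ along $Z$. Then $N^\bullet Z$ is co-Segal, and $N^1Z=\Sigma Z$. It is the push-out of
\[
Z\leftarrow[\bullet]\times Z\to[\bullet]\times1 ,
\]
where $Z$ on the left is a constant cosimplicial object. Hence, whenever $Z^0=1$,
\begin{equation}\label{equ-adjunction}
\Map(N^\bullet U,Z^\bullet)\simeq\Map(U,\Tot Z^\bullet).
\end{equation}

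The next result is an unpointed form of the theorem of \cite{Hopkins,KSV}. We include a proof.

\begin{prop}\label{prop-descent}
The functors $N^\bullet$ and $\Tot$ are inverse equivalences between objects with simply connected fibres and co-Segal objects for which $Z^1$ has $3$-connective fibres.
\end{prop}

\begin{proof}
Everything is computed on fibres, so we may work with spaces. Let $Z^\bullet$ be co-Segal, with $Z^1$ $c$-connective and $c\geq3$. The argument for Lemma \ref{lemma-wedge}(i) shows that $Z^k\to M^kZ^1$ is $(k(c-1)+1)$-connected. So $\Tot_k\to\Tot_{k-1}$ is $(k(c-2)+1)$-connected. In particular $\Tot Z^\bullet$ is simply connected.

We claim that $\Sigma\Tot Z^\bullet\to Z^1$ is an equivalence. The space $\Tot_k$ is the limit of the spaces $Z^S$ over the non-empty subsets $S\subset[k]$. Adding it as initial vertex gives a cartesian $(k+1)$-cube.

The codegeneracies show that, in homology, the edge $\{i,j\}$ is the sum of the consecutive edges between $i$ and $j$. Hence
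\[
\tilde H_*(Z^S)=\tilde H_*(Z^1)\otimes\ker(\BZ^S\to\BZ),
\]
naturally in $S$. All the spaces $Z^S$ are simply connected. It follows that, for non-empty $S_0$, the face $S_0\subset S\subset[k]$ is strongly cocartesian and has $(c-1)$-connected edges. If this face has dimension $t$, it is $(1+t(c-2))$-cartesian by \cite[Theorem 2.3]{Goo2}.

By the dual theorem \cite[Theorem 2.6]{Goo2}, the whole cube is $(k+2+(k+1)(c-2))$-cocartesian. On reduced chains this says that
\[
\tilde C_*(\Tot_kZ^\bullet)\to\Tot_k\tilde C_*(Z^\bullet)
\]
is $(2+(k+1)(c-2))$-connected. The normalized terms of $\tilde C_*(Z^\bullet)$ vanish outside degree $1$, so the target is $\Sigma^{-1}\tilde C_*(Z^1)$. Letting $k$ tend to infinity proves the claim.

By the co-Segal condition, the counit $N^\bullet\Tot Z^\bullet\to Z^\bullet$ is then an equivalence. If $Z$ is simply connected, the unit $Z\to\Tot N^\bullet Z$ is a map of simply connected spaces. Its suspension is an equivalence by the claim, so the unit is an equivalence.
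\end{proof}

Fix an object $U$ of $\cC$ and an object $Z$ under $\Sigma U$. Let $\cD(Z)$ be the space of \emph{desuspensions} of $Z$. These are the objects under $U$ with simply connected fibres, together with an equivalence under $\Sigma U$ from their suspension to $Z$.

Let $\cD_k(Z)$ be the space of $k$-truncated co-Segal objects under $N^\bullet U$ which extend $Z^1=Z$. Thus $\cD_1(Z)$ is a point.

Let $\cL(Z)$ be the space of lifts of the diagonal $Z\to Z\times Z$ to $H(Z)$ which restrict on $\Sigma U$ to
\begin{equation}\label{equ-prescribed}
\Sigma U\xrightarrow{\ \text{pinch}\ }\Sigma U\vee\Sigma U\to Z\vee Z\to H(Z).
\end{equation}
The pinch map of a desuspension gives a point of $\cL(Z)$.

\begin{prop}\label{prop-tower}
Suppose that $Z$ is $c$-good with $c\geq3$, and that $\Sigma U\to Z$ has dimension at most $d$. Then:
\begin{enumerate}
\item[(i)] $\cD(Z)\simeq\lim_k\cD_k(Z)$;
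\item[(ii)] $\cD(Z)\to\cD_k(Z)$ is $((k+1)(c-2)+r+2-d)$-connected;
\item[(iii)] $\cD(Z)\to\cL(Z)$ is $(3c+r-d-4)$-connected.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from Proposition \ref{prop-descent} and \eqref{equ-adjunction}.

For (ii), let $k\geq2$ and fix a point of $\cD_{k-1}(Z)$. Write $U^\bullet=N^\bullet U$, and let $L^k$ denote latching objects. Put
\[
L=L^kZ^\bullet\cup_{L^kU^\bullet}U^k .
\]
An extension to degree $k$ under $U^\bullet$ is a factorization $L\to Z^k\to M^kZ$ \cite[\S A.2.9]{HTT}. It is co-Segal exactly when the composite $Z^{\vee k}\to L\to Z^k$ is an equivalence. So the fibre of $\cD_k(Z)\to\cD_{k-1}(Z)$ is the space of lifts in
\begin{equation}\label{diag-reedy}
\vcenter{\xymatrix{Z^{\vee k}\ar@{=}[r]\ar[d]&Z^{\vee k}\ar[d]\\ L\ar[r]\ar@{-->}[ur]&M^kZ.}}
\end{equation}

We claim that the left-hand map has dimension at most $d+k-2$. For $k=2$ it is a cobase change of $\Sigma U\to Z$.

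Let $k\geq3$. The latching object is the colimit over the proper non-empty subsets $S\subset[k]$. Hence the relative chains of $(L,U^k)$ have a filtration whose quotients are the chains of $(Z^S,U^S)$, shifted up by $k-|S|$. This pair is acyclic when $|S|=1$, and otherwise has dimension at most $d$. So $U^k\to L$ has dimension at most $d+k-2$. The map $U^k\to Z^{\vee k}$ has dimension at most $d$, and $d+1\leq d+k-2$. The claim follows from the exact sequence of the triple.

By Lemmas \ref{lemma-lift} and \ref{lemma-wedge}(i), the map $\cD_k(Z)\to\cD_{k-1}(Z)$ is $(k(c-2)+r+2-d)$-connected. These numbers increase with $k$, which proves (ii).

For (iii), diagram \eqref{diag-reedy} with $k=2$ identifies $\cD_2(Z)$ with the space of lifts of the diagonal to $Z\vee Z$ that extend the pinch map of $\Sigma U$. By Lemmas \ref{lemma-lift} and \ref{lemma-wedge}(ii), the map $\cD_2(Z)\to\cL(Z)$ is $(3c+r-d-3)$-connected. Combine this with the case $k=2$ of (ii).
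\end{proof}

\section{A model of a Poincar\'e embedding in codimension at least three}\label{section-model}

\begin{defin}\label{def-coherent}
A \emph{coherent collapse} is a co-Segal object $Z^\bullet=(Y^\bullet,X^\bullet)$ of $\cC$ under $N^\bullet U_0$ such that $Z^1$, viewed under $U_1$, is a collapse. The space of $k$-truncated objects of this kind is $\cE_k(f)$.
\end{defin}

A point of $\cE_1(f)$ is a collapse $Z=(Y,X)$ together with a \emph{push-off}. This is a second section $s$ of $Y$, with a homotopy from its image in $X$ to the image of the second section $t$ of $V$. By Lemma \ref{lemma-collapsegood}, the object $Z$ is $q$-good. Since $m+1\leq n$, the map $\Sigma U_0\to Z$ has dimension at most $n$.

\begin{proof}[Proof of Theorem \ref{thm-model}]
By Lemma \ref{lemma-recognize}, the fibre of $\cE(f)\to\cE_1(f)$ over $(Z,s)$ is $\cD(Z,s)$. The fibre of $\cE_k(f)\to\cE_1(f)$ is $\cD_k(Z,s)$ by definition. Apply Proposition \ref{prop-tower} with $U=U_0$, $c=q$ and $d=n$. The formulas for $A$ and $C$ come from Proposition \ref{prop-descent}.
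\end{proof}

The estimate of Theorem \ref{thm-model} for $k=1$ is one too weak to give Theorem \ref{thm-unknot}. We now show that, in a range, the choice of a push-off and the choice of a comultiplication cancel each other.

\begin{prop}\label{prop-cancel}
The map $\cE(f)\to\cN$ is $\kappa$-connected.
\end{prop}

\begin{proof}
Fix a collapse $Z=(Y,X)$. Let $\cF$ be the fibre over it and let $\cP$ be its space of push-offs. Then $\cF$ fibres over $\cP$, with fibres $\cD(Z,s)$. We will construct a $\kappa$-connected map from $\cF$ to a contractible space.

\smallskip\noindent\emph{Step 1: linearization.}
By Proposition \ref{prop-tower}(iii), the map $\cD(Z,s)\to\cL(Z,s)$ is $\kappa$-connected.

Let $\cL'(Z,s)$ be defined like $\cL(Z,s)$, except that the lift is required to agree with \eqref{equ-prescribed} only on $U_1$. Then $\cL(Z,s)$ is a fibre of the restriction map from $\cL'(Z,s)$ to the space of lifts over $\Sigma U_0$ relative to $U_1$. The map $U_1\to\Sigma U_0$ has dimension at most $m$. By Lemmas \ref{lemma-lift} and \ref{lemma-wedge}(iii), this last space has connectivity bound
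\[
(2q-1)+r-1-m=\kappa+2,
\]
that is, it is $(\kappa+2)$-connective. So $\cL(Z,s)\to\cL'(Z,s)$ is $(\kappa+1)$-connected.

Let $\cP'$ be the space of stable push-offs. Its points are pairs $(\sigma,\gamma)$, where $\sigma\in\Omega^\infty\Gamma_P\bar Y$ and $\gamma$ is a path in $\Omega^\infty\Gamma_Pf^*\bar X$ from the image of $\sigma$ to $f^*[t]$. Apply the same two lemmas to $Z\to\Omega^\infty\bar Z$. They show that $\cP\to\cP'$ is $(\kappa+2)$-connected.

The definition of $H(Z)$ uses the second section only through its stable class. The same is true of the lift prescribed on $U_1$. Over $P$ this lift is the canonical null-homotopy of $(-[s])\otimes0$, and over $W$ it does not involve $s$.

Thus the family $\cL'(Z,s)$ is pulled back from $\cP'$. Let $\cF'$ be its total space over $\cP'$. We have obtained a $\kappa$-connected map $\cF\to\cF'$.

\smallskip\noindent\emph{Step 2: description of $\cF'$.}
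Let $\Delta_Y\colon\bar Y\to\bar Y\otimes\bar Y$ be the reduced diagonal, and define $\Delta_X$ in the same way. The function $y\mapsto([y]-\sigma)\otimes[y]$ is adjoint to $\Delta_Y-\sigma\otimes\id$. So a point of $\cF'$ consists of $(\sigma,\gamma)$ and the following data:
\begin{enumerate}
\item[(a)] a homotopy $h_P$ from $\Delta_Y$ to $\sigma\otimes\id$;
\item[(b)] a homotopy $h_W$ from $\Delta_X$ to $[t]\otimes\id$;
\item[(c)] an identification of the restriction of $h_W$ to $\bar Y$ with the image of $h_P$ followed by $\gamma\otimes\id$;
\item[(d)] an identification of $e^*h_W$ with the homotopy $h_V$ given by the pinch map of $V$.
\end{enumerate}
Since $\bar X=f_!\bar Y$, restriction is an equivalence
\[
\map_W(\bar X,\bar X\otimes\bar X)\simeq\map_P(\bar Y,f^*(\bar X\otimes\bar X)).
\]
So (b) and (c) together are a contractible choice. We may regard $h_W$ as determined by $h_P$ and $\gamma$.

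\smallskip\noindent\emph{Step 3: $\cF'$ is contractible.}
Consider the maps
\[
\Gamma_P\bar Y\xrightarrow{\ -\otimes\id\ }\map_P(\bar Y,\bar Y\otimes\bar Y)\xrightarrow{\ e^\sharp\ }\map_W(\bar V,f_!(\bar Y\otimes\bar Y)).
\]
The second is an equivalence by universality. The composite is an equivalence by Lemma \ref{lemma-universal}(ii). So the first is an equivalence, and the space of pairs $(\sigma,h_P)$ is contractible.

Fix such a pair. The path $e^*h_W$ is a fixed path followed by the image of $\gamma$ under
\[
\Gamma_Pf^*\bar X\to\map_W(\bar V,f_!(f^*\bar X\otimes\bar Y))\simeq\map_W(\bar V,\bar X\otimes\bar X).
\]
This map is an equivalence by Lemma \ref{lemma-universal}(ii), applied with $E=f^*\bar X$. Hence $\gamma\mapsto e^*h_W$ is an equivalence of path spaces. So $\gamma$ and (d) together are also a contractible choice.
\end{proof}

\section{The self-intersection invariant}\label{section-mu}

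It remains to determine the space $\cN$ in a range. For a spectrum $E$, let $\Psi E$ be the genuine $C_2$-fixed point spectrum of the norm $E\otimes E$ \cite{HHR}. We use three standard properties.

\begin{enumerate}
\item[($\Psi$1)] There is a natural cofibre sequence $(E\otimes E)_{hC_2}\to\Psi E\to E$.
\item[($\Psi$2)] For a pointed space $K$, the diagonal gives a natural map $\delta_K\colon\bar K\to\Psi\bar K$. Its composite with the forgetful map $\Psi\bar K\to\bar K\otimes\bar K$ is $\Delta_K$.
\item[($\Psi$3)] The assembly map and the forgetful map form a fibre sequence
\[
\Sigma\Psi E\to\Psi\Sigma E\to\Sigma E\otimes\Sigma E .
\]
Its null-homotopy is induced by the null-homotopy $\theta$ of the diagonal $S^1\to S^1\wedge S^1$ that the pinch map provides.
\end{enumerate}
Property ($\Psi$1) is isotropy separation. Property ($\Psi$3) comes from the cofibre sequence $(C_2)_+\to S^0\to S^{\mathrm{sgn}}$. Indeed $S^1\wedge S^1=S^{1+\mathrm{sgn}}$, and $\theta$ sweeps out one of the two hemispheres bounded by the diagonal circle.

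Apply $\Psi$ fibrewise and consider the maps
\[
\bar V\xrightarrow{\ \beta\ }\Psi f_!\sY\xleftarrow{\ \alpha\ }f_!\Psi\sY ,
\]
where $\beta=\Psi(\se)\circ\delta_V$ and $\alpha$ is the assembly map. By ($\Psi$1),
\[
\cofib\alpha\simeq\cofib\big(f_!(\sY\otimes\sY)\to f_!\sY\otimes f_!\sY\big)_{hC_2}.
\]
By \eqref{equ-spivak}, $\map_W(\bar V,\cofib\alpha)$ is the spectrum $\BL(f)$ of \eqref{equ-L}.

\begin{defin}
The \emph{self-intersection} $\mu(f)\in\Omega^\infty\BL(f)$ is the composite of $\beta$ with the projection to $\cofib\alpha$.
\end{defin}

Thus $\cA(f)$ is the space of lifts of $\beta$ along $\alpha$. Define $\cA_j$ in the same way from $\Sigma^jV$, $\Sigma^j\sY$ and $\Sigma^j\se$, so that $\cA_0=\cA(f)$.

The stabilization of a point $(Y,X)$ of $\cN_j$ is canonically $(\Sigma^j\sY,\Sigma^j\se)$. By naturality of the diagonal, $f_!(\delta_Y)\circ e$ is a point of $\cA_j$. Suspension followed by assembly maps $\cA_j$ to $\cA_{j+1}$. Naturality of the diagonal again gives commutative squares
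\begin{equation}\label{diag-ladder}
\vcenter{\xymatrix{\cN_j\ar[r]\ar[d]&\cN_{j+1}\ar[d]\\ \cA_j\ar[r]&\cA_{j+1}.}}
\end{equation}

\begin{lemma}\label{lemma-Aconn}
The spectrum $\BL(f)$ is $(r+n-2m)$-connective, and the space $\cA_j$ is $(r+n-2m-1+j)$-connective.
\end{lemma}

\begin{proof}
Before taking orbits, $\cofib\alpha$ is
\[
f_!\big(\sY\otimes\cofib(\sY\to f^*f_!\sY)\big).
\]
The inner cofibre is $(q+r)$-connective, as in the proof of Lemma \ref{lemma-collapsegood}. So $\BL(f)$ is $(2q+r-n)$-connective, and $2q+r-n=r+n-2m$.

Suspending $j$ times adds $j$ to both $q$ and $n$. Finally, the space of paths between two points of an $i$-connective space is $(i-1)$-connective.
\end{proof}

\begin{lemma}\label{lemma-stable}
The connectivity of $\cN_j$ tends to infinity with $j$.
\end{lemma}

\begin{proof}
The families $\sY$ and $\bar V$ are finite. For large $j$, therefore, $\Sigma^j\sY$ is the suspension spectrum of a sectioned space with simply connected fibres, and $\Sigma^j\se$ comes from an unstable map. So $\cN_j$ is non-empty.

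Let $(Y,e)$ and $(Y',e')$ be two points of $\cN_j$. A map between them is stably a map of universal pairs, so it is an equivalence. The space of paths between them is thus the fibre over $e'$ of the map of spaces of sectioned maps
\[
\Map_P(Y,Y')\to\Map_W(\Sigma^jV,f_!Y').
\]
The stable version of this fibre is contractible by universality.

The pairs $(Y,P)$ and $(\Sigma^jV,W)$ have cohomological dimension at most $n+j$, and the targets have $(q+j)$-connective fibres. By the Freudenthal theorem and obstruction theory, stabilization is $(2q+j-n-1)$-connected on both mapping spaces. So the space of paths is $(2q+j-n-2)$-connective.
\end{proof}

\begin{lemma}\label{lemma-ladder}
In \eqref{diag-ladder}, the map $\cN_j\to\cN_{j+1}\times_{\cA_{j+1}}\cA_j$ is $(\kappa+2j+2)$-connected.
\end{lemma}

\begin{proof}
Fix $Z'=(Y',X')$ in $\cN_{j+1}$, with structure map $e'\colon V'=\Sigma^{j+1}V\to X'$. We use Section \ref{section-desusp} with $U=\Sigma^jU_1$. This object is sectioned, so the two sections of $Z'$ agree.

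Conditions (b) and (c) of Definition \ref{def-collapse} can be checked after suspension when the fibres are simply connected. Hence the fibre of $\cN_j\to\cN_{j+1}$ over $Z'$ is $\cD(Z')$. By Lemma \ref{lemma-collapsegood}, Proposition \ref{prop-tower}(iii) applies with $c=q+j+1$ and $d=n+j+1$. It shows that $\cD(Z')\to\cL(Z')$ is $(\kappa+2j+2)$-connected. It remains to identify this map with the map between the horizontal fibres of \eqref{diag-ladder}.

Argue as in Step 2 of Proposition \ref{prop-cancel}, with $\sigma=0$. A point of $\cL(Z')$ is a null-homotopy $h$ of $\Delta_{Y'}$, together with an identification of the induced null-homotopy of $\Delta_{X'}\circ e'$ with the one given by the pinch map of $V'$. By universality, $h$ is the same as a null-homotopy of
\begin{equation}\label{equ-underlying}
f_!(\Delta_{Y'})\circ e'\colon\bar V'\to f_!(\bar Y'\otimes\bar Y').
\end{equation}

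On the other hand, ($\Psi$3) gives a map of fibre sequences
\[
\xymatrix{
\Sigma f_!\Psi\Sigma^{-1}\bar Y'\ar[r]\ar[d]&f_!\Psi\bar Y'\ar[r]\ar[d]&f_!(\bar Y'\otimes\bar Y')\ar[d]\\
\Sigma\Psi\Sigma^{-1}\bar X'\ar[r]&\Psi\bar X'\ar[r]&\bar X'\otimes\bar X'.}
\]
The lifting problems that define $\cA_j$ and $\cA_{j+1}$ are those for the first two columns. Consider the fibre of $\cA_j\to\cA_{j+1}$ over $f_!(\delta_{Y'})\circ e'$. By the diagram, it is the space of null-homotopies of \eqref{equ-underlying} which lift the null-homotopy given by the pinch map of $V'$. This is $\cL(Z')$.

Finally, a desuspension $Y'=\Sigma Y$ gives a point of $\cL(Z')$ in two ways: through its pinch map, and through \eqref{diag-ladder}. In both cases the null-homotopy of $\Delta_{Y'}=\Delta_{S^1}\wedge\Delta_Y$ is $\theta\wedge\Delta_Y$, naturally in the desuspension. So the two maps $\cD(Z')\to\cL(Z')$ agree.
\end{proof}

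\begin{proof}[Proof of Theorem \ref{thm-class}]
By Lemmas \ref{lemma-Aconn} and \ref{lemma-stable}, the map $\cN_j\to\cA_j$ is $(\kappa+2)$-connected for large $j$. By Lemma \ref{lemma-ladder} and downward induction, the same holds for $j=0$. Proposition \ref{prop-cancel} then shows that the composite
\[
\cE(f)\to\cN\to\cA(f)
\]
is $\kappa$-connected. It is surjective on components if $\kappa\geq0$, and bijective on components if $\kappa\geq1$. Statements (i) and (ii) follow, because $\cA(f)$ is a space of paths in $\Omega^\infty\BL(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-unknot}]
Put $\varepsilon=r+n-2m-1$. The space $\cA(f)$ is $\varepsilon$-connective by Lemma \ref{lemma-Aconn}. The fibres of $\cE(f)\to\cA(f)$ are $\kappa$-connective, and
\[
\kappa=\varepsilon+q-3\geq\varepsilon .
\]
So $\cE(f)$ is $\varepsilon$-connective. It is non-empty if $\varepsilon\geq0$ and connected if $\varepsilon\geq1$.
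\end{proof}

\section{Examples of knotted embeddings}\label{section-examples}

We first compute the lowest homotopy group of $\BL(f)$. The group $G(f)$ of Corollary \ref{corol-first} makes sense for every $q\geq3$.

\begin{lemma}\label{lemma-bottom}
If $P$ is simply connected and $r\geq2$, then $\pi_{r+n-2m}\BL(f)\cong G(f)$.
\end{lemma}

\begin{proof}
The lowest homotopy group of a fibre of $\sY=D_P\otimes\nu^{-1}$ is $\pi_q=H^m(P;\BZ)$. The pair $(P\times_WP,P)$ is $(r-1)$-connected. By the Hurewicz theorem,
\[
H_r(P\times_WP,P)\cong\pi_r(P\times_WP,P)\cong\pi_{r+1}(f).
\]
So, before taking orbits, the lowest homotopy group in \eqref{equ-L} is
\[
H^m(P;\BZ)\otimes H^m(P;\BZ)\otimes\pi_{r+1}(f).
\]
The involution exchanges the first two factors with the sign $(-1)^q$. It acts on the third by $-1$, because it reverses the paths in $W$. Homotopy orbits give coinvariants on the lowest homotopy group.
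\end{proof}

\begin{proof}[Proof of Corollary \ref{corol-first}]
If $r=2m-n+1$, then $\kappa=q-3\geq1$, $\pi_0\BL(f)=0$ and $\pi_1\BL(f)\cong G(f)$. If $r=2m-n$, then $\kappa=q-4\geq0$ and $\pi_0\BL(f)\cong G(f)$. Apply Theorem \ref{thm-class}.
\end{proof}

\begin{example}\label{ex-wedge}
Let $p\geq2$ and $n\geq2p+3$, and let
\[
f\colon P=S^{n-2p-1}\vee S^{n-p-1}\to S^n
\]
be the constant map. Here $q=p+1$ and $r=n-2p-1=2m-n+1$, so the unknotting condition fails by one. The group $G(f)$ is $\BZ$ for even $p$ and $\BZ/2$ for odd $p$.

For $p\geq3$ the Poincar\'e embeddings of $f$ are in bijection with this group. For $p=2$ we have $\kappa=0$, so they still map onto it. Thus the bound in Theorem \ref{thm-unknot}(ii) cannot be lowered in any codimension at least three.

For even $p$, Lambrechts and Stanley \cite[Proposition 9.1]{LS} exhibit two embedded polyhedra with the rational homotopy type of $P$ whose complements have different cohomology algebras. Corollary \ref{corol-first} gives the complete integral list for $P$ itself when $p\geq3$.
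\end{example}

\begin{example}
Let $P$ be a point and $W=S^n$, with $n\geq4$, so that $m=0$ and $r=n-1$. A Poincar\'e embedding is a homotopy $(n-1)$-sphere $A$ with a pointed equivalence $\Sigma A\simeq S^n$. Hence $\cE(f)=F_n/G_n$, where $G_n$ is the monoid of self-equivalences of $S^{n-1}$ and $F_n$ is the monoid of pointed self-equivalences of $S^n$.

Theorem \ref{thm-unknot} says that $F_n/G_n$ is $(2n-3)$-connected. By Theorem \ref{thm-class} and Lemma \ref{lemma-bottom}, its next homotopy group is $\BZ$ for odd $n$ and $\BZ/2$ for even $n$. This recovers a classical computation, and shows that the connectivity in Theorem \ref{thm-unknot} is also attained in higher degrees.
\end{example}

\end{document}
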